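\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{THM}{Theorem}[section]
\newtheorem{COR}[THM]{Corollary}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bG}{\bar G}
\newcommand{\bx}{\mathbf x}
\newcommand{\del}{\partial}

\title{Excited at slack water:\\ Logarithmic superdiffusion of a three-dimensional random walk with competing drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the walk on $\Z^3$ whose first coordinate has drift $\beta/3$ at new sites and drift $-\mu/3$ at sites visited before. For every small $\mu>0$ we find a value of $\beta$ at which the speed is zero. We prove that at this value the first coordinate is recurrent, grows like $\sqrt n\,(\log n)^{1/20}$, and converges on this scale to Brownian motion.
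\end{abstract}

\section{Introduction}

The excited random walk of Benjamini and Wilson \cite{BW} is pushed to the right whenever it stands on a site for the first time. Holmes \cite{H} added a push to the left on all later visits, obtaining the \emph{excited random walk with drift} (ERWD). He showed that the two effects can be balanced. If the drifts are $\beta/d$ and $-\mu/d$ and $d\ge9$, then the speed vanishes at some $\beta_0(\mu)$, which is unique when $d\ge12$. He conjectured existence and uniqueness for all $d\ge3$, and asked whether the first coordinate is recurrent at $\beta_0$. This paper concerns the balanced walk in dimension three.

When $\mu=0<\beta$ and $d\ge2$ the walk is ballistic, and renewal theory gives a central limit theorem \cite{BR}. Renewal theory is not available at zero speed. The cut times of \cite{BSZ} and the expansion of \cite{HH}, on which \cite{H} rests, require $d\ge6$. In dimension three there is a further difficulty. The first coordinate is a martingale plus an affine function of the number of visited sites, and for simple random walk on $\Z^3$ this number has variance of order $n\log n$ \cite{JP}. Thus the interaction matters on every scale, however small the drifts are. One might guess that the displacement is of order $\sqrt{n\log n}$. We show that feedback between the walk and its trace reduces the power of the logarithm from $1/2$ to $1/20$.

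Logarithmic corrections for a walk driven by its own history were predicted in \cite{APP} for the planar true self-avoiding walk. For its continuous analogue, see the superdiffusive bounds of \cite{TV} and the weak coupling limit of \cite{CG}. Exact corrections have been proved for a diffusion in a critically correlated incompressible drift \cite{ABK} and for weakly self-avoiding walk on $\Z^4$ \cite{BBS}. These proofs use an explicit invariant measure or a field-theoretic representation, and ERWD is not known to have either. Without such structure, Elboim and Kozma \cite{EK} recently proved that weakly once-reinforced walk is diffusive for $d\ge6$. We know of no earlier result on the fluctuations of the balanced ERWD in dimension three.

\subsection{Main results and organisation}

ERWD on $\Z^3$ is the nearest-neighbour walk with $\omega_0=0$ and
\[
\mathbb Q(\omega_{n+1}=\omega_n+e\mid \omega_0,\dots,\omega_n)=
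\begin{cases}
(1+\beta\, e_1\cdot e)/6,&\omega_n\notin\{\omega_0,\dots,\omega_{n-1}\},\\
(1-\mu\, e_1\cdot e)/6,&\text{otherwise}.
\end{cases}
\]
We write $x^{[i]}$ for the coordinates of $x$, and $r=0.659\ldots$ for the probability that simple random walk on $\Z^3$ never returns to its starting point.

\begin{THM}[Superdiffusive invariance principle]\label{thm:main}
There is $\mu_0>0$ with the following property. For every $\mu\in(0,\mu_0)$ there are $\beta_0\in(0,\mu)$ and $\sigma>0$ such that, when $\beta=\beta_0$, the process
\[
\sqrt{\frac3n}\left(\frac{\omega^{[1]}_{\lfloor nt\rfloor}}{\sigma(\log n)^{1/20}},\ \omega^{[2]}_{\lfloor nt\rfloor},\ \omega^{[3]}_{\lfloor nt\rfloor}\right),\qquad t\ge0,
\]
converges in law as $n\to\infty$, locally uniformly, to standard Brownian motion in $\mathbb R^3$. As $\mu\downarrow0$ we have $\beta_0\sim(r^{-1}-1)\mu$ and $\sigma\sim(15r^2\mu^2/\pi^2)^{1/20}$.
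\end{THM}

The proof also gives the following. For $d=3$ and small $\mu$ it establishes the existence of a zero-speed point, as conjectured in \cite{H}, and answers the recurrence question at that point.

\begin{COR}\label{cor:main}
For these parameters, almost surely, $\omega_n/n\to0$ and $\omega^{[1]}$ visits every integer infinitely often.
\end{COR}

The drifts are held fixed as $n\to\infty$. We do not prove that $\beta_0$ is unique, and we do not treat large $\mu$.

The exponent arises as follows. On time scale $n$, let $D$ be the ratio of the horizontal to the transverse diffusivity, and let $g$ be the dimensionless drift that one piece of the path induces on another. We prove a discrete form of
\[
\frac{dg}{d\log n}\approx-\frac53\,\frac{g^3}{32\pi^2},\qquad
\frac{d\log D}{d\log n}\approx\frac13\,\frac{g^2}{32\pi^2}.
\]
This gives $g^2\asymp1/\log n$ and $D\asymp(\log n)^{1/10}$.

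The general plan, in which one linearises a change of scale and tunes the unstable parameter, is that of the rigorous renormalisation group \cite{BK,BBS}. From \cite{EK} we take the idea of an adversary outside a box as a substitute for spatial independence, and the use of capacity to limit dense regions. The signed form of the resulting product bound is known in cryptography as indistinguishability amplification \cite{MPR}.

Section \ref{sec:blocks} sets up an induction on scales. In Section \ref{sec:crowd} we show that dense regions are very unlikely, and in Section \ref{sec:exp} we deduce that a change of scale is described accurately by a polynomial map. Its linear part is analysed in Section \ref{sec:lin}, and the coefficients $-5/3$ and $1/3$ are found in Section \ref{sec:third}. Section \ref{sec:proof} completes the proofs.

\section{Blocks and the induction hypothesis}\label{sec:blocks}

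Fix a large integer $B$ and put $L=500B$. The constants $C,c>0$ do not depend on $B$. Define
\begin{gather*}
K_j=(\mu^{-2}+j)^{1/(2B)},\qquad \Lambda_j=(\log K_j)^2,\qquad N_j=\lceil e^{\sqrt{\log K_j}}\rceil,\\
n_0=K_0^{20},\qquad n_{j+1}=K_jn_j,\qquad D_j=(1+15\pi^{-2}r^2\mu^2\log n_j)^{1/10}.
\end{gather*}
We often omit the index on $K,\Lambda,N$, which vary slowly with $j$. Note that $\Lambda^C\ll N=K^{o(1)}$. All estimates hold for $\mu$ small depending on $B$, uniformly in $j$ and in $\beta\in[0,\mu]$. We write $x\preceq y$ for $x\le K^{o(1)}y$. This notation and $O(\cdot)$ may depend on $B$. A quantity is \emph{negligible} if it is smaller than every power of $1/K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\subsection{Blocks and the free walk}

Tile $\Z^3$ by boxes, called level-$j$ \emph{cells}, one of them centred at $0$. Their side lengths $R^{[1]},R^{[2]},R^{[3]}$ are the odd integers nearest to $\Lambda_j\sqrt{n_jD_j}$, $\Lambda_j\sqrt{n_j}$, $\Lambda_j\sqrt{n_j}$. Distances at level $j$ are measured by $|x|_j=\max_i|x^{[i]}|/R^{[i]}$.

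To switch interactions on and off, we give each step a colour. A step from $x$ has drift $-\mu/3$ if $x$ carries a mark of its colour, and drift $\beta/3$ otherwise. It then leaves such a mark at $x$. ERWD uses a single colour.

A \emph{block} is a piece of path of one colour, defined recursively. A level-$0$ block stops with probability $1/(n_0+1)$ before each step, and also stops once its displacement has $|\cdot|_0\ge1/2$. A level-$(j+1)$ block is a succession of level-$j$ blocks. After each of these it stops if its total displacement has $|\cdot|_{j+1}\ge1/2$. Otherwise a coin is tossed, which stops it with probability $1/K_j$. There is one exception. Translate the level-$j$ tiling to the starting point of the level-$(j+1)$ block. No coin is tossed if the current translated cell already contains $10N_j$ earlier endpoints of its sub-blocks.

A block stays within distance $1$ of its start. It is \emph{isolated} if no other block has its colour. Let $\nu_j$ be the law of the displacement $\xi$ of an isolated level-$j$ block. For a list $\bx=((x_i,y_i))_{i\le k}$, let $Z_j(\bx)$ be the probability that $k$ blocks of one colour, started in turn at the $x_i$, end at the $y_i$. The quantities we follow are
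\begin{equation}\label{obs}
\begin{gathered}
a_j=\tfrac12\E(\xi^{[1]})^2,\qquad b_j=\tfrac12\E(\xi^{[2]})^2,\qquad m_j=\frac{\E\xi^{[1]}}{\sqrt{a_j}},\qquad g_j=\frac{\Gamma_j}{a_jb_j},\\
\Gamma_j=\sum_{x,y,y'}(y'-x)^{[1]}\big[Z_j((0,y),(x,y'))-\nu_j(y)\nu_j(y'-x)\big].
\end{gathered}
\end{equation}

Consider the continuous-time walk that jumps by each of $\pm e_1$ at rate $a$, and by each other unit vector at rate $b$. Let $\gamma=\gamma_{a,b}$ be its law at an exponential time of mean one. The \emph{free walk} has independent steps of law $\gamma$. A sum of a geometric number of free steps, with mean $K$, has law $\gamma'=\gamma_{Ka,Kb}$. At level $j$ we always take $a/a_j$ and $b/b_j$ to be $1+O(K^{-B})$.

In \emph{diffusive units} we divide the coordinates by $\sqrt a,\sqrt b,\sqrt b$, write lattice sums as integrals, and write $\del_i,\del_i^2,\Delta$ for the symmetric difference operators. Under hypothesis (c) below, a cell has sides of order $\Lambda$ and the mesh is at most $K^{-9}$. Put $G_\lambda=(\lambda-\Delta)^{-1}$. Then $\gamma=G_1$, and the Green function of the free walk is $\bG=\delta+G_0$.

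The heat kernel is a product of one-dimensional kernels. Its differences of order $k$ are bounded by $Ct^{-k/2}$ in $L^1$ and by $Ct^{-(k+3)/2}$ in $L^\infty$. With the local limit theorem this gives $c/(1+|x|)\le G_0(x)\le C/|x|$, the bound $|\nabla G_0(x)|\le C|x|^{-2}$ for $|x|\ge1$, and
\begin{equation}\label{green}
G_0(x)-G_\lambda(x)=\frac{\sqrt\lambda}{4\pi}+O\big(\lambda(|x|+K^{-9})\big),\qquad 0\le G_0-G_\lambda\le C\sqrt\lambda .
\end{equation}
Changing $a,b$ by bounded factors changes $\bG$ by a bounded factor.

From now on $\lambda=1/K$, $z=1-\lambda$, and $\bG_\lambda=\sum_{k\ge0}z^k\gamma^{*k}=\delta+zG_\lambda$. The Green function of $\gamma'$ is $\bG'=\delta+\lambda G_0$. Taking Fourier transforms gives $\bG'*\bG_\lambda=\bG$, $\bG'*G_\lambda=G_0$, and the identity in
\begin{equation}\label{H}
H:=\bG-z\bG_\lambda=\lambda\,\bG_\lambda*\bG'*\bG_\lambda\le C\sqrt\lambda+2\lambda\bG .
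\end{equation}
The kernel $H$ counts the free paths along which at least one coin succeeds.

Let $\bar\gamma$ be $\gamma$ conditioned on $|x|_j\le1$. A \emph{ghost} is an independent jump of law $\bar\gamma$ that leaves no marks. Since $\|\gamma-\bar\gamma\|_1$ is negligible, we may exchange the two laws in polynomially many steps.

\subsection{Interaction kernels}

For lists with $|y_i-x_i|_j\le1$ put
\[
W_j(\bx)=\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}Z_j(\bx_S)\prod_{i\notin S}\bar\gamma(y_i-x_i).
\]
Link two entries if their starts are within distance $3$, and call the components \emph{clusters}. Then $Z_j$, and hence $W_j$, factorises over clusters.

Let $\mc W$ be the space of complex functions on connected lists of length at most $L$ that are invariant under translations and under the lattice symmetries fixing $e_1$, and that satisfy
\begin{equation}\label{sumrule}
\sum_{y_k}W(\bx)=0,\qquad\text{where $y_k$ is the last endpoint.}
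\end{equation}
Since a block does not affect its predecessors, $W_j\in\mc W$. We use the norm
\[
\|W\|=\sum_{k\le L}\ \sum_{\bx:\,x_1=0}|W(\bx)|\prod_{i<k}\bG(x_{i+1}-y_i).
\]

\begin{LEM}\label{lem:cluster}
Consider lists of length at most $L$ whose starts lie in a set of diffusive volume $v\ge1$. Weight the first start by a measure of mass $\preceq v$, and each gap $x_{i+1}-y_i$ by a kernel $\preceq\bG+1$. Then the sum of $\prod_{\rm clusters}|W|$ over lists with $s$ clusters is $\preceq(v\|W\|)^s$. The corresponding multilinear bound also holds.
\end{LEM}

\begin{proof}
Between points of one cluster, $1\preceq\bG$. Between different clusters, $\bG\le C$. So the weight of a start that is not first in its cluster is $\preceq\bG$, measured from the previous endpoint in that cluster. The first start of each cluster contributes a factor $\preceq v$.
\end{proof}

If $a,b$ are changed by a relative amount $\eta$, the new kernel satisfies
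\begin{equation}\label{recentre}
\|W_j^{\rm new}\|\preceq\|W_j\|+\eta,\qquad\text{provided }\|W_j\|\le1 .
\end{equation}
Indeed, $W^{\rm new}_j(\bx)=\sum_SW_j(\bx_S)\prod_{i\notin S}(\bar\gamma-\bar\gamma^{\rm new})(y_i-x_i)$. The term $S=\emptyset$ has norm $\preceq\eta$. In the other terms, sum out the entries outside $S$. This leaves gap kernels $\preceq\bG$, because $G_0$ is locally square integrable, and Lemma \ref{lem:cluster} applies with $v\preceq1$.

\subsection{Games and the hypothesis}

A \emph{game} at a level-$j$ cell $Q$ is played against a machine that holds the marks. Distances are from the centre of $Q$, and the \emph{core} is the ball of radius $17$. In each round the player either marks a site at distance more than $19$, or names a colour and a start within distance $20$. In the second case the machine runs a block and reports its endpoint. If the start is outside the core, it reports the whole path. The player may randomise, and stops after finitely many rounds.

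A \emph{restart} occurs when a block does not start where its predecessor ended, and one of these two points is in the core. A game is \emph{legal} if there are no restarts and at most $N$ blocks start in $Q$. Any walk made of blocks defines a game at each cell, since the player has enough information to simulate the blocks starting beyond distance $20$.

\medskip\noindent\textbf{Hypothesis $(\mathrm H_j)$.}
\begin{itemize}
\item[(a)] In every legal game at a level-$j$ cell $Q$, isolating all blocks that start in $Q$ changes the law of the transcript by at most $K^{-B/2}$ in $\ell^1$.
\item[(b)] $\|W_j\|\le K^{-3B/4}$ for $\gamma=\gamma_{a_j,b_j}$. If $j\ge1$, then $a_j/(K_{j-1}a_{j-1})$ and $b_j/(K_{j-1}b_{j-1})$ are within $K^{-B}$ of $1$.
\item[(c)] The numbers $6a_j/(n_jD_j)$, $6b_j/n_j$ and $-g_jD_j^5/(12r\mu)$ lie in $[1/2,2]$.
\end{itemize}
Part (b) gives $\|\nu_j-\gamma\|_1\preceq K^{-3B/4}$. Part (c) gives $K^{-B}/\Lambda\le|g_j|\le CK^{-B}$.

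The probability of a transcript $t$ factorises as $\pi(t)w(t)$, where $\pi$ collects the conditional probabilities of the player's choices and $w$ those of the replies. Call cells \emph{separated} if their centres are at distance at least $50$. Machines at separated cells do not communicate, so a joint transcript has probability $\pi(t)\prod_iw_i(t_i)$. The next lemma is the product principle of \cite{EK,MPR}.

\begin{LEM}\label{lem:product}
For a player facing several machines, and for functions $f_i\ge0$,
\[
\sum_t\pi(t)\prod_if_i(t_i)\le\prod_i\ \sup_{\pi_i}\sum_{t_i}\pi_i(t_i)f_i(t_i).
\]
\end{LEM}

\begin{proof}
Let $v_i(t_i)$ be the supremum on the right over continuations of a partial transcript $t_i$. Then $v_i\ge f_i$, and for each instruction $v_i(t_i)$ is at least the sum of $v_i$ over the possible replies. An instruction concerns only one machine, so $\prod_iv_i$ has the same two properties in the joint game. Now use induction on the number of rounds.
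\end{proof}

For a function $P$ of finite sets write $P[X;Y]=\sum_{X'\subset X}(-1)^{|X\setminus X'|}P(X'\cup Y)$ and $P[X]=P[X;\emptyset]$.

\begin{LEM}[Expansion in cells]\label{lem:cells}
Assume $(\mathrm H_j)$. Consider a process of level-$j$ blocks that is a joint game without restarts at any separated subfamily of a family $\mc C$ of at most $K^{20}$ cells. Let $P(X)$ be the law of data known to all these players when the blocks starting in $\mc C\setminus X$ are isolated. Restrict it to an event on which no cell of $\mc C$ has more than $N$ starts. For each fixed $s\ge1$ there are coefficients depending only on $\mc C$ and $s$ such that
\[
\Big\|P(\mc C)-\sum_{|X|<s}c_XP(X)\Big\|_1\le K^{-cBs},\qquad\sum_X|c_X|\le K^{21s}.
\]
The same holds with ghosts in place of isolated blocks, if there are at most $K^4$ blocks.
\end{LEM}

\begin{proof}
Order $\mc C$. Then
\[
P(\mc C)=\sum_{|X|<s}P[X]+\sum_{|X|=s}P[X;\{Q:Q>\max X\}].
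\]
Each $X$ in the last sum contains $s/50^3$ separated cells. At these, apply Lemma \ref{lem:product} with $f_i=|w_i-w_i^{\rm isolated}|$ on legal transcripts and $f_i=0$ otherwise. By (a), the last sum has norm at most $(2K^{20})^s(K^{-B/2})^{s/50^3}$. Replacing $K^4$ ghosts by isolated blocks changes a law by $o(K^{-B/2})$. So (a) holds, with an extra factor $2$, for machines that also run ghosts.
\end{proof}

\section{Crowded cells}\label{sec:crowd}

In this section blocks of levels $j$ and $j+1$ are called \emph{small} and \emph{large}. Fix a large cell $Q'$, and let $\BB_s$ be the $|\cdot|_{j+1}$-ball of radius $s$ about its centre. Other cells and distances are at level $j$.

A \emph{run} is a finite sequence of small blocks produced as follows. A player chooses the colours, sees all endpoints, and sees and controls everything outside $\BB_{15}$. Inside $\BB_{15}$ each block starts where its predecessor ended, apart from at most $L$ restarts. The small blocks are grouped into large ones, either by the rule of Section \ref{sec:blocks} or by the \emph{coin rule}, which tosses a coin after every small block and never stops otherwise. Restarts within a large block have length at most $2$, and at most $N_{j+1}$ large blocks start in $Q'$. A cell is \emph{crowded} once $N/2$ small blocks have started in it.

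\begin{PRP}\label{prp:crowd}
Assume $(\mathrm H_j)$.
\begin{itemize}
\item[(i)] Consider a game at $Q'$ with at most $L$ restarts and at most $N_{j+1}$ starts in $Q'$. W.o.p., for every block starting in $Q'$, the conditional law of its displacement given the preceding transcript is within $K^{-1/3}$ of $\nu_{j+1}$, in the bounded Lipschitz metric for $|\cdot|_{j+1}$.
\item[(ii)] Assume also that $j\ge1$ and $(\mathrm H_{j-1})$ holds. In any run, w.o.p., no crowded cell meets $\BB_5$, and no large block starting in $Q'$ reaches displacement $|\cdot|_{j+1}\ge1/2$.
\end{itemize}
\end{PRP}

\begin{proof}
The game in (i) defines a run, so consider any run. Let $\xi_k$ be the displacement of the $k$th small block, and $\mc G_k$ the player's information when it starts. Call this block \emph{early} if its cell meets $\BB_{12}$ and it is among the first $N$ to start there, and \emph{late} otherwise. There are at most $K^2$ early blocks.

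\medskip\noindent\emph{Step 1: early blocks are almost free.}
For an early block, let $\delta_k$ be the $\ell^1$ distance between $\gamma$ and the law of $\xi_k$ given the transcript of the game at its cell. For $\theta\in\{2,K^{-1/4}\}$ we claim that, w.o.p.,
\begin{equation}\label{early}
\sum_{k\text{ early}}\E[\delta_k\wedge\theta\mid\mc G_k]\le N^2\theta .
\end{equation}
At most $CLN$ early blocks follow a restart in the game at their cell. Let $Y_Q\le N\theta$ be the sum of $\delta_k\wedge\theta$ over the other early blocks in $Q$. By (a) and (b), $\E Y_Q\le3NK^{-B/2}$ against any player. Lemma \ref{lem:product} then gives, for a separated family of cells,
\[
\E\exp\Big(\sum_QY_Q/(N\theta)\Big)\le\E\prod_Q\big(1+2Y_Q/(N\theta)\big)\le2 .
\]
The cells split into $C$ such families, so $\sum_k\delta_k\wedge\theta$ has $L^s$ norm $O(sN\theta)$. The dual of Doob's maximal inequality states that $\|\sum_k\E[f_k|\mc G_k]\|_s\le s\|\sum_kf_k\|_s$ for arbitrary $f_k\ge0$. Taking $s=\Lambda$ proves \eqref{early}.

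By maximal coupling there are variables $\zeta_k$ of law $\gamma$, each independent of the past, such that w.o.p.\ $\zeta_k=\xi_k$ for all but $N^3$ early blocks.

\medskip\noindent\emph{Step 2: w.o.p.\ the number of crowded cells meeting $\BB_{10}$ is $\preceq1$.}
Apart from restarts and the end of the run, a successful coin in $Q'$ starts a large block in $Q'$. So w.o.p.\ $\preceq K$ coins are tossed there. With $\preceq1$ exceptions, each visited cell of $\BB_{1/3}$ is within distance $1$ of a toss. Hence, w.o.p.,
\begin{equation}\label{centre}
\#\{\text{early blocks starting in }\BB_{1/3}\}\preceq K .
\end{equation}

Let $\mc A_k$ be the union of the cells crowded before block $k$, and $\mc A$ the final union. Begin an \emph{excursion} whenever none is in progress and block $k$ starts at some $x\in\BB_{12}\setminus\mc A_k$. Its ideal path is $x,x+\zeta_k,x+\zeta_k+\zeta_{k+1},\dots$, killed on leaving the fixed set $\BB_{12}\setminus\mc A_k$. If the run ceases to follow this path, close the excursion and complete the ideal path independently.

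W.o.p.\ each ideal path spends at most $\Lambda^C$ steps in any cell, and at most $K\Lambda^C$ steps in $\BB_{12}$. Then all blocks in excursions are early, and $\preceq1$ excursions are closed prematurely. Let $u$ be the sum of the killed Green measures of the excursions. This is the compensator of their total ideal occupation measure. By Bernstein's martingale inequality and \eqref{centre}, w.o.p.,
\[
u(Q)\ge1\quad\text{for every crowded }Q\subset\BB_{12},\qquad u(\BB_{1/3})\preceq K .
\]
The rest of this step is deterministic.

From any point of a cell, the free walk leaves directly into a prescribed face-neighbour with probability at least $\Lambda^{-C}$. Indeed, it moves a few diffusive units away from the boundary with probability $c$, and each doubling of that distance costs another factor $c$. Hence $u(Q_2)\ge\Lambda^{-C}u(Q_1)$ if $Q_2\subset\BB_{12}$ shares a face with $Q_1$ and is never crowded.

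Put $\tilde u(x)=u(\{y:|y-x|_j\le1\})$. It follows that $\tilde u\ge\Lambda^{-C}$ at the points of $\BB_{11}$ within distance $1$ of $\mc A$. At the other points of $\BB_{11}$ we have $\tilde u\ge\gamma*\tilde u$, since $u\ge\gamma*u$ on $\BB_{12}\setminus\mc A$. Let $\mc A'$ be a union of $s$ crowded cells meeting $\BB_{10}$, and let $G^\circ$ be the free Green function killed outside $\BB_{11}$. Then
\[
\tilde u(x)\ge\Lambda^{-C}\,\mathbb P_x(\text{hit $\mc A'$ before leaving }\BB_{11})
\ge\Lambda^{-C}\frac{G^\circ(x,\mc A')}{\sup_yG^\circ(y,\mc A')}.
\]
The denominator is at most $\Lambda^Cs^{2/3}$. Also $G^\circ$ is symmetric, and $G^\circ(y,\BB_{1/4})\ge cK$ for $y\in\mc A'$. Summing over $x\in\BB_{1/4}$ gives $u(\BB_{1/3})\ge\Lambda^{-C}Ks^{1/3}$. Thus $s\preceq1$.

\medskip\noindent\emph{Step 3: proof of (i).}
Consider the maximal stretches of late blocks that meet $\BB_9$, cut at restarts. By Step 2 each has diameter $\preceq1$. Their number is also $\preceq1$, since all but $L+1$ of them follow an early block next to a crowded cell. So the path of a large block starting in $Q'$ stays within distance $\preceq1$ of the sum of the $\zeta_k$ over its early sub-blocks.

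Under the rule of Section \ref{sec:blocks}, $\preceq1$ of its late sub-blocks are followed by a toss, and $\preceq1$ of its early sub-blocks are not, because both can happen only near crowded cells. Under either rule, therefore, it has w.o.p.\ at most $K\Lambda$ early sub-blocks. The last assertion of (ii) follows.

Now attach a coin to every early sub-block, using the actual coin if there is one. The sum of the $\zeta_k$ up to the first success has law $\gamma'$ and is independent of the past. Outside a negligible event and an event of conditional probability $\preceq1/K$, the large block ends at that success. Its displacement then differs from the sum by $\preceq K^{-1/2}$ in $|\cdot|_{j+1}$. By Markov's inequality, its conditional law is w.o.p.\ within $K^{-1/2+o(1)}$ of $\gamma'$. The case of a single block shows that the same is true of $\nu_{j+1}$.

\medskip\noindent\emph{Step 4: no crowded cell meets $\BB_5$.}
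Suppose that one does. Pass repeatedly to a cell within distance $K^{1/4}$ that became crowded earlier. By Step 2 this ends at a cell $Q$ meeting $\BB_6$. So it suffices to fix such a $Q$ and show that w.o.p.\ it has fewer than $N/2$ starts at the first time $\tau$ when a cell within distance $K^{1/4}$ is crowded.

Let $\rho_k$ be the bounded Lipschitz distance between $\gamma$ and the law of $\xi_k$ given $\mc G_k$. Part (i) at the preceding level, and \eqref{early} with $\theta=K^{-1/4}$, give $\sum_{\rm early}\rho_k\preceq K^{-1/4}$ w.o.p.

Take a Lipschitz bump $\chi\ge1_Q$ supported within distance $2$ of $Q$. Take a smooth cutoff $\eta$ that equals $1$ on $\BB_7$ and is supported in $\BB_8$. In large-cell coordinates, let $\psi$ be a high power of $(1-\sum_i(x^{[i]}/9)^{100})_+$. It is subharmonic outside $\BB_{1/4}$, and strictly so on $\BB_{8.5}\setminus\BB_{1/4}$. Set
\[
f=\eta\,(\bG*\chi)-K^{-1/4}\psi .
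\]
The bounded Lipschitz norm of $f$ is at most $\Lambda^C$. The cutoff contributes at most $\Lambda^CK^{-3/2}$ to $\gamma*f-f$, and this is absorbed by the term in $\psi$. Hence
\[
\gamma*f-f\le-\chi+CK^{-5/4}1_{\BB_{1/3}}+O(K^{-9}).
\]
Stop at $\tau$, or earlier if one of the bounds above is about to fail. Each late stretch changes $f$ by $\preceq K^{-1/4}$, and each restart changes it by at most $\Lambda^C$. Sum the increments of $f$, using \eqref{centre} and the bound on $\sum\rho_k$. This shows that, from any stopping time, the expected number of further starts in $Q$ is at most $\Lambda^C$. The probability of $N/2$ starts is therefore at most $\exp(-N/\Lambda^C)$.
\end{proof}

\section{The formula for a change of scale}\label{sec:exp}

A \emph{trial} at a given level is a sequence of at most $K^2$ consecutive blocks, with starts in a ball of radius $K^3$ and at most $N$ starts in each cell. A player who sees the endpoints declares each block in advance to be \emph{real} or a ghost. Real blocks share one colour and must start in a fixed union of cells $\Omega$. The player may also make at most $N^2$ \emph{moves} of the current position, between points at distance at least $25$ from $\Omega$.

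We refine a trial of large blocks into small blocks by the coin rule, a large ghost becoming a sequence of small ghosts. Call the outcome \emph{regular} if no small cell within large distance $2$ of $\Omega$ is crowded, no large block starting in $\Omega$ reaches displacement $1/2$, and every large block has at most $NK$ sub-blocks. On regular outcomes the two stopping rules agree for real blocks.

Suppose the hypothesis holds at the small level and the one below it. Then, for any predictable choice of small blocks to be turned into ghosts,
\begin{equation}\label{regular}
\mathbb P(\text{the outcome is not regular})\le K^{-BL/2}.
\end{equation}
To see this, realise each small ghost as an isolated block followed, with probability at most $\|\nu-\bar\gamma\|_1$, by a restart of length at most $2$. The probability of more than $L$ restarts among $K^4$ blocks is at most $K^{(5-3B/4)L}$. Now apply Proposition \ref{prp:crowd}(ii) at every large cell near $\Omega$ that can be reached.

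For the rest of this section assume that $j\ge2$ and that $(\mathrm H_i)$ holds for all $i\le j$.

\begin{PRP}[Expansion in blocks]\label{prp:trunc}
In a level-$j$ trial, let $P(S)$ be the law of the outcome when all blocks with indices outside $S$ are made ghosts. Then
\[
\Big\|P({\rm all})-\sum_{|S|\le L}P[S]\Big\|_1\le K^{-10B},\qquad
\|P({\rm all})-P(\emptyset)\|_1\le K^{C-3B/4}.
\]
\end{PRP}

\begin{proof}
Refine to level $j-1$. Let $\mc C$ consist of the reachable small cells near $\Omega$. Let $P(S,X)$ be the law, restricted to regular outcomes, when in addition all small blocks starting outside $X$ are ghosts. Apply \eqref{regular} and Lemma \ref{lem:cells}, with $s=10B$, to each law in the first expression. There are at most $K^{2L+1}$ of these laws. The total error is at most $K^{2L+2}(K^{-cBs}+K^{-BL/2})$, which is $o(K^{-10B})$ since $L=50s$ and $B$ is large. As $\sum|c_X|\le K^{21s}$, it remains to prove that for $|X|<s$,
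\begin{equation}\label{visitors}
\Big\|P({\rm all},X)-\sum_{|S|\le L}P(\cdot,X)[S]\Big\|_1\preceq K^{-L/2}.
\end{equation}

Call a large block a \emph{visitor} if one of its sub-blocks starts in $X$. For a fixed outcome, $P(S,X)$ depends only on which visitors belong to $S$. So the difference in \eqref{visitors} vanishes on outcomes with at most $L$ visitors. There are always at most $sN$ visitors. If we index them by order of appearance, the difference becomes a signed sum of $\preceq1$ restricted probability laws. In each of these laws, all small blocks starting outside $X$ are ghosts.

In such a law, consider a small block starting in $X$. The conditional probability that there is a next one, and that it belongs to a different large block, is $\preceq K^{-1/2}$. This follows from \eqref{H} if no move intervenes, and from the decay of $\bG$ for each of the $N^2$ possible moves. To have more than $L$ visitors, this must happen $L$ times in $sN$ attempts. This proves \eqref{visitors}.

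For the second bound, note that $P[S]$ is obtained by giving the blocks in $S$ the joint weight $W_j$, provided all are declared real. Summing over the ghosts and moves between two of them gives a kernel at most $C(\bG+N^2)$. Apply Lemma \ref{lem:cluster}.
\end{proof}

\begin{PRP}\label{prp:a}
Part (a) of $(\mathrm H_{j+1})$ holds.
\end{PRP}

\begin{proof}
Take a legal game at $Q'$, and use signs $\pm$ for the two versions compared in (a). Apply Lemma \ref{lem:cells} to the small cells meeting $\BB_3$, with $s$ an absolute constant such that $cs\ge1$. Crowding is negligible by Proposition \ref{prp:crowd}. So it suffices to prove that $\|P^+(X)-P^-(X)\|_1\le K^{C-3B/4}$ for $|X|<s$.

Link cells of $X$ at distance at most $60$, and let $\Omega$ be the union of the components meeting $\BB_2$. Then $P^+(X\setminus\Omega)=P^-(X\setminus\Omega)$, since every sub-block of a large block starting in $Q'$ is isolated in both. We must therefore bound, for either sign, the effect of isolating the small blocks that start in $\Omega$. These interact only with each other.

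Suppose first that just one colour is left unisolated in $\Omega$. Let the player simulate everything beyond distance $26$ from $\Omega$. Replace the at most $CN$ isolated blocks within that distance by ghosts, at cost $\preceq K^{-3B/4}$. The result is a trial, and Proposition \ref{prp:trunc} bounds the effect by $K^{C-3B/4}$.

In general, telescope over the at most $CN$ blocks starting in $\Omega$. The effect is at most the sum of the expected $\ell^1$ distances between their conditional laws and $\nu_j$, with expectations taken under the law in which they are all isolated. Each conditional law depends only on blocks of its own colour. By the triangle inequality, its expected distance is at most twice the one-colour bound. At most $CN$ colours occur, and we sum over them in order of appearance.
\end{proof}

We now define a polynomial map $F$ from $\mc W$ to the space at the next level, formed with $\gamma'$. Given a list $((x'_i,y'_i))_{i\le k}$ of large blocks, sum over all lists of at most $L$ small blocks divided into $k$ non-empty consecutive groups. The summand is $\prod_{\rm clusters}W$, multiplied for the $i$th group by the following factors:
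\begin{itemize}
\item $\bG_\lambda$ from $x_i'$ to the first start of the group;
\item $z\bG_\lambda$ across each gap within the group;
\item $\lambda\bG_\lambda$ from the last endpoint of the group to $y_i'$.
\end{itemize}
To obtain $F(W)$, restrict to connected large lists and discard small lists that extend beyond distance $K$ from $x_1'$. Then restore \eqref{sumrule} by subtracting $\bar\gamma'(y'_k-x'_k)$ times the sum over $y_k'$. The last two corrections are negligible, by the exponential decay of $G_\lambda$.

\begin{PRP}\label{prp:F}
We have $\|W_{j+1}-F(W_j)\|\le K^{-9B}$. The part of $F$ of degree $s$ has multilinear norm at most $K^{Cs}$.
\end{PRP}

\begin{proof}
On the gaps of a connected list, $\bG'\preceq\sum_{i\le\Lambda^3}(\gamma')^{*i}$. So the norm is bounded by $K^{o(1)}$ times the largest $\ell^1$ norm obtained by separating the $k$ large blocks with at most $\Lambda^3$ free large steps per gap.

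For each subset of the $k$ blocks declared real, refine to level $j$. By \eqref{regular} we obtain a level-$j$ trial, in which the player tosses the coins. Expand it by Proposition \ref{prp:trunc}, and use \eqref{regular} again to remove the restriction to regular outcomes in each term. The alternating sum defining $W_{j+1}$ cancels those $S$ that miss one of the $k$ blocks. Summing over the small ghosts and the coins gives $F(W_j)$.

For the second claim, sum over the large endpoints. By \eqref{H} every gap then has weight $z\bG_\lambda\le\bG$ or $H\le\bG$, and Lemma \ref{lem:cluster} applies.
\end{proof}

\section{The linearisation step}\label{sec:lin}

We show that $F$ contracts all but four directions. These correspond to the drift, the two diffusivities and the pair interaction. Let $A={\rm diag}(\sqrt K,1,1,1)$.

\begin{PRP}\label{prp:lin}
At each level there are linear maps $\ell:\mc W\to\mathbb C^4$ and $V:\mathbb C^4\to\mc W$, of norm $\preceq1$ and with $\ell V={\rm id}$, such that
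\[
F(W)=VA\ell W+\mc E(W).
\]
Here $\mc E(0)=0$, and $\mc E$ has Lipschitz constant at most $K^{-1/3}$ on $\{\|W\|\le K^{-C}\}$.
\end{PRP}

\begin{proof}
Use diffusive units. Let $\Sigma(y)$ be the sum of $W$ over lists with first start $0$ and last endpoint $y$, with weight $z\bG_\lambda$ on each gap. Define $\Sigma^0$ in the same way with weight $\bG$. Let $\Sigma^1$ be the sum over all ways of replacing one factor $\bG$ in $\Sigma^0$ by $1$. All three kernels have support of radius $\preceq1$, and have total mass zero by \eqref{sumrule}. Put
\[
\ell W=\Big(\int y^{[1]}\Sigma^0,\ \tfrac12\int(y^{[1]})^2\Sigma^0,\ \tfrac12\int(y^{[2]})^2\Sigma^0,\ \int y^{[1]}\Sigma^1\Big).
\]
Let $V\theta$ vanish on lists of length at least three, and set
\begin{align*}
(V\theta)(x,y)&=\Big[-\Big(\theta_1-\frac{\theta_4}{4\pi}\Big)\del_1+\theta_2\del_1^2+\theta_3(\del_2^2+\del_3^2)\Big](\gamma*\gamma)(y-x),\\
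(V\theta)((x,y),(x',y'))&=-\theta_4\int\gamma(s-x)\gamma(y-s)\gamma(s-x')\,\del_1\gamma(y'-s)\,ds .
\end{align*}
We restrict $V\theta$ to connected lists and correct it as we did $F$.

We have $\gamma*\bG*\gamma=G_0-G_1$. So by \eqref{green} the two contributions of $\theta_4$ to $\Sigma^0$ cancel up to $O(K^{-9})$, while $\Sigma^1=-\theta_4\del_1\gamma*\gamma$ up to negligible terms. Hence $\ell V={\rm id}+O(K^{-8})$, and we may replace $V$ by $V(\ell V)^{-1}$. By Proposition \ref{prp:F}, it remains to show that for $\|W\|=1$ the linear part of $F(W)$ differs from $VA\ell W$ by $\preceq K^{-1/2}$.

\emph{One large block.} The linear part is $\lambda\bG_\lambda*\bG_\lambda*\Sigma$. Since $\Sigma$ has mass zero, replacing $\bG_\lambda$ by $G_\lambda$ costs $\preceq K^{-1/2}$. By \eqref{green}, $\Sigma=\Sigma^0-\sqrt\lambda\,\Sigma^1/(4\pi)$, up to a kernel of mass zero and norm $\preceq\lambda$. The differences of order $i\le3$ of $\lambda G_\lambda*G_\lambda$ have $L^1$ norm at most $CK^{1-i/2}$. Expand this function to second order. By symmetry, only the moments that appear in $\ell$ contribute more than $K^{-1/2+o(1)}$. Rescaling space by $\sqrt K$ gives the one-block part of $VA\ell W$.

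\emph{At least two large blocks.} With $k$ large blocks, the first factor $\bG_\lambda$ has mass $K$. Each of the $k-1$ gaps between groups contributes $H\preceq K^{-1/2}\bG$. By \eqref{sumrule} we may subtract from the last factor $\lambda\bG_\lambda$ its translate based at the first small start $s$, which gains $K^{-1/2+o(1)}$. The norm is therefore $\preceq K^{1-k/2}$. This suffices for $k\ge3$.

For $k=2$, first expand the last factor to first order about $s$, with remainder $\preceq\lambda$ in $L^1$. Then replace $z\bG_\lambda$ by $\bG$ within groups, and replace the outer factors $\bG_\lambda$ by $G_\lambda$. Finally, base the two middle factors at $s$. Each change costs $\preceq K^{-1/2}$. For the middle factors this holds because $H$ is replaced in the error term by at most a constant times
\[
\lambda\bG'*\bG_\lambda=\lambda\bG\qquad\text{or}\qquad
\lambda\,|G_\lambda(\cdot+y)-G_\lambda|*G_0\preceq\lambda\quad(|y|\preceq1).
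\]
What remains is
\[
-(\ell W)_4\,\lambda^2\int G_\lambda(s-x)G_\lambda(y-s)G_\lambda(s-x')\,\del_1G_\lambda(y'-s)\,ds .
\]
In dimension three, rescaling turns this into the two-block part of $VA\ell W$.
\end{proof}

A \emph{window} is an interval of levels $[i_0,i_1]$ whose length is bounded in terms of $B$. In a window we use $\gamma_{a_{i_1},b_{i_1}}$ at the last level, and divide the parameters by $K_i$ on passing down to level $i$. By (b), \eqref{recentre} and Proposition \ref{prp:F}, the true kernels satisfy the assumptions of the next lemma whenever $i_0\ge2$ and the hypothesis holds up to level $i_1$.

\begin{LEM}\label{lem:shadow}
Let two sequences in a window have norms at most $K^{-C}$, and let each satisfy $W_{i+1}=F(W_i)+O(K^{-9B})$. Then for $i>i_0$,
\[
\|W_i-\tilde W_i\|\preceq|\ell(W_{i_1}-\tilde W_{i_1})|+K^{-9B}+K^{-(i-i_0)/4}\|W_{i_0}-\tilde W_{i_0}\| .
\]
\end{LEM}

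\begin{proof}
With $\theta_i=\ell W_i$, the exact recursion reads
\begin{equation}\label{bvp}
\theta_i=A^{-1}\big(\theta_{i+1}-\ell\mc E(W_i)\big),\qquad W_{i+1}=V\theta_{i+1}+(1-V\ell)\mc E(W_i).
\end{equation}
Solve the first equation backwards from $i_1$. Then $w_i=\max_{k\ge i}\|W_k-\tilde W_k\|$ satisfies $w_{i+1}\preceq|\theta_{i_1}-\tilde\theta_{i_1}|+K^{-9B}+K^{-1/3}w_i$. Iterate this inequality.
\end{proof}

The definitions \eqref{obs} extend holomorphically to small $W\in\mc W$. For this, put $\nu=\bar\gamma+W$ on single blocks and $Z-\nu\otimes\nu=W-W\otimes W$ on connected pairs. If $\|W\|\le K^{-3}$, direct integration of $V\theta$ gives
\begin{equation}\label{read}
\Big|\Big(m(W)+\frac{g(W)}{4\pi},\ \frac{a(W)}a-1,\ \frac{b(W)}b-1,\ g(W)\Big)-\theta\Big|\preceq\|W-V\theta\|+K^{-2}|\theta|+K^{-9B}.
\end{equation}

\begin{COR}\label{cor:crude}
Let $j\ge100$. Suppose that $(\mathrm H_i)$ holds for $i\le j$, that $\|W_2\|\le K_2^{23-B}$, and that $|m_j|\le\Lambda K^{-B}$. Then $\|W_j\|\preceq K^{-B}$, part (b) of $(\mathrm H_{j+1})$ holds, and
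\begin{equation}\label{crude}
m_{j+1}=\sqrt K\Big(m_j+\frac{g_j}{4\pi}\Big)+O(K^{1/4-B}),\qquad g_{j+1}=g_j\big(1+O(K^{-1/5})\big).
\end{equation}
\end{COR}

\begin{proof}
Compare with the zero sequence in the window $[\max(2,j-B^2),j]$. This gives $\|W_{j-1}\|\preceq|\theta_j|+K^{-B}$. By \eqref{bvp} and \eqref{read},
\[
\|W_j\|\preceq K^{-B},\qquad|\theta_j-(m_j+g_j/4\pi,0,0,g_j)|\preceq K^{-B-1/3}.
\]
Hence $\|W_{j+1}-VA\theta_j\|\preceq K^{-B-1/3}$. Now use \eqref{read} at level $j+1$, and then \eqref{recentre}.
\end{proof}

\section{The third-order computation}\label{sec:third}

The error in \eqref{crude} is far larger than $g_j^3$. However, Lemma \ref{lem:shadow} shows that kernels forget their origin, so we may compute the finer terms in any convenient model.

Fix a smooth, radial, compactly supported $\varphi$ with integral $1$, and put $\varphi_0=\int\varphi(x)/(4\pi|x|)\,dx$. With $\mathsf B$ a standard Brownian motion, the reference model is
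\begin{equation}\label{ref}
dX_t=\sqrt2\,d\mathsf B_t+e_1\Big(v-h\varphi_0+h\int_0^t\varphi(X_t-X_s)\,ds\Big)dt .
\end{equation}
Its blocks have independent exponential durations of mean $1/\epsilon\ge1$, and the integral includes all earlier blocks. We use only its Taylor coefficients in $(v,h)$. Define $m,a,b,\Gamma$ as in \eqref{obs}, and put
\[
\bar v=v/\sqrt\epsilon,\qquad I=\frac{\log(1/\epsilon)}{32\pi^2}.
\]

\begin{LEM}\label{lem:graphs}
We have $\epsilon b=1$. There are real constants $c_1,c_2$ such that, as power series in $(\bar v,h)$,
\begin{align*}
m&=\bar v+O(1)h+(\text{degree}\ge3),\\
\epsilon a&=1+\big(\tfrac13I+c_1+O(\epsilon^c)\big)h^2+O(1)\bar vh+O(1)\bar v^2+(\text{degree}\ge4),\\
\epsilon^2\Gamma&=h+\big(-\tfrac43I+c_2+O(\epsilon^c)\big)h^3+O(1)\bar vh^2+(\text{degree}\ge4).
\end{align*}
\end{LEM}

\begin{proof}
By reflection, $m$ and $\Gamma$ are odd in $(v,h)$ and $a$ is even. Expand the characteristic function of the displacement by Duhamel's formula. Each factor $\varphi$ gives a chord from an earlier time, its \emph{tail}, to a later time, its \emph{head}. A chord of momentum $q$ has weight $h\hat\varphi(q)\,dq/(2\pi)^3$. A time interval of momentum $k$ has weight $\hat G(k)=(\epsilon+|k|^2)^{-1}$. A head, or an insertion of constant drift, carries the factor $ik_1$, where $k$ is the momentum of the following interval.

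A chord with nothing between its ends combines with the constant drift into an insertion $ik_1\tau(k)$, where
\[
\tau(k)=v+h\int\varphi(x)\frac{e^{-\sqrt\epsilon|x|}\cos(k\cdot x)-1}{4\pi|x|}\,dx
=v+h\Big(\tau_0(k)-\frac{\sqrt\epsilon\,\hat\varphi(k)}{4\pi}+O(\epsilon)\Big)
\]
and $|\tau_0(k)|\le C(|k|^2\wedge1)$.

Write $\simeq$ for equality up to a constant plus $O(\epsilon^c)$. For a Schwartz function $\Phi$ on $\mathbb R^6$ with $\Phi(0)=1$, let $J[P]=\iint P\,\hat G(k)^2\hat G(l)\hat G(k+l)\Phi$. Then
\begin{equation}\label{ints}
\begin{gathered}
\iint\hat G(k)\hat G(l)\hat G(k+l)\Phi\simeq I,\qquad J[k_1^2]\simeq\tfrac13I,\qquad J[k_1l_1]\simeq-\tfrac16I,\\
\iint k_1l_1\hat G(k)^2\hat G(l)^2\Phi\simeq0 .
\end{gathered}
\end{equation}
In the first two integrals, the choice of $\Phi$ affects only a term that converges absolutely at $\epsilon=0$, at a power rate. So we may use a radial cutoff in $k$ alone, together with
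\[
\int\hat G(l)\hat G(k+l)\frac{dl}{(2\pi)^3}=\frac1{4\pi|k|}\arctan\frac{|k|}{2\sqrt\epsilon}.
\]
For the third, $l_1+k_1/2$ is odd under $l\mapsto-k-l$. After symmetrising in this way and in $(k,l)\mapsto(-k,k+l)$, the cutoff in $J[k_1(l_1+k_1/2)]$ is $O(|k|\,|l+k/2|)$, so this integral is $\simeq0$. For the fourth, symmetrise separately in $k$ and $l$.

\emph{The mean and the variance.} To first order $m=\tau(0)/\sqrt\epsilon$. Two successive insertions contribute $\tau(0)^2/\epsilon$ to $\epsilon a$. An insertion inside a chord contributes a multiple of $h\int\del_1\hat\varphi(k)\,k_1\hat G(k)^2\tau(k)$. Both contributions have the asserted form, with no logarithm. Two crossing chords contribute $h^2$ times
\[
\frac{\del}{\del p_1}\Big|_{p=0}\iint\hat\varphi(k)\hat\varphi(l)\,(p+l)_1\hat G(p+k)\hat G(p+k+l)\hat G(p+l)
\simeq I-2\big(-\tfrac16+\tfrac16+\tfrac13\big)I=\tfrac13I .
\]

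\emph{The pair interaction.} At least one chord joins the two blocks, and the momenta of such chords sum to zero. Taking the mean displacement removes the factor $ik_1$ at the last head. A graph vanishes if any other head is followed by zero momentum. The single chord contributes $h$ to $\epsilon^2\Gamma$.

Drift and self-interaction in the earlier block contribute nothing to the order considered. With one joining chord, that block contributes only its mean duration. With two, it contributes an even function of their momentum $k$, which is integrated against $k_1\hat G(k)$.

The third-order graphs with an insertion in the later block are multiples of $h^2\int k_1^2\hat G(k)^3\tau(k)$, with a Schwartz cutoff. They contribute $O(1)\bar vh^2$, and a coefficient $\simeq0$ to $h^3$.

It remains to list the other third-order graphs. We record the later block as a word, in which \texttt{M} is the head of a joining chord, and \texttt{s},\,\texttt{S} and \texttt{t},\,\texttt{T} are the tails and heads of its own chords. The word \texttt{stMTS} gives the last integral in \eqref{ints}. So does \texttt{MMM}, for two of the six orders of its tails. Every remaining graph has the form $J[P]$. In the table, multiplicities count the orders of the tails in the earlier block.
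\[
\begin{array}{l|c|r}
\text{word}&P&\text{coefficient of }I\\\hline
\texttt{sMtST}&-k_1l_1&1/6\\
\texttt{stMST}&k_1l_1&-1/6\\
\texttt{stSMT}&-k_1^2&-1/3\\
\texttt{sMSM}&-2k_1(k_1+l_1)&-1/3\\
\texttt{MsMS}&-2k_1l_1&1/3\\
\texttt{sMMS}&-2k_1(k_1+l_1)&-1/3\\
\texttt{MMM}&4k_1l_1&-2/3
\end{array}
\]
The last column sums to $-4/3$.
\end{proof}

\begin{PRP}[The flow of the parameters]\label{prp:flow}
Let $M=B^2$ and $j\ge B^3$, and suppose that the assumptions of Corollary \ref{cor:crude} hold at level $j+M$. Put $\iota=\log K_j/(32\pi^2)$. Then, with errors $O(K^{C-4B})$,
\begin{equation}\label{flow}
g_{j+1}=g_j-\tfrac53\iota g_j^3,\qquad\frac{a_{j+1}}{K_ja_j}=1+\tfrac13\iota g_j^2,\qquad\frac{b_{j+1}}{K_jb_j}=1 .
\end{equation}
\end{PRP}

\begin{proof}
We work in the window $[j-M,j+M]$.

\emph{A reference family.} Add two parameters $\alpha,\alpha'$ to \eqref{ref} by dilating the first coordinate by $\sqrt{1+\alpha}$ and the other two by $\sqrt{1+\alpha'}$. This changes neither $m$, nor $g=\Gamma/(ab)$, nor the ratios in \eqref{flow}. Put the resulting generator on the lattice, in the diffusive units of level $j-M$, by replacing derivatives with symmetric differences. Its level-$i$ blocks have mean duration $n_i/n_{j-M}$.

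Let $U(\vartheta)\in\mc W$ consist of the terms of degrees one to three in $\vartheta=(v,\alpha,\alpha',h)$ of its kernel at level $j-M$, restricted and corrected as before. By Duhamel's formula and the $L^1$ heat kernel bounds, its coefficients have norm $\preceq1$. Moreover $\ell\,DU(0)={\rm id}+o(1)$. For the parameter $h$ this holds because the subtraction of $\varphi_0$ cancels the first moment of $\Sigma^0$, its second moments vanish by parity, and $\int\varphi=1$.

To third order in $\vartheta$, the iterates of $F$ applied to $U(\vartheta)$ agree with the reference kernels, up to negligible coefficients. Indeed, reference blocks obey the coin rule exactly, so the full expansion $\sum_SP[S]$ is exact. To third order only $|S|\le6$ contributes. Factorisation over clusters fails only if a block travels a fixed fraction of a cell, which has negligible weight. Finally, $F$ has polynomially bounded coefficients, so negligible errors stay negligible.

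Comparing the momentum integrands shows that the lattice coefficients of the normalised observables differ from their continuum values by at most $K^{CM}n_{j-M}^{-1/2}$. This is less than $K^{-M}$, because $j\ge B^3$.

\emph{Matching.} The map $\vartheta\mapsto\ell U(\vartheta)$ has a holomorphic inverse on the ball of radius $K^{-1}$. Given $\phi\in\mathbb C^4$ with $|\phi|\le K^{-C}$, solve \eqref{bvp} with the boundary conditions
\[
\theta_{j+M}=\phi,\qquad\tilde W_{j-M}=U(\vartheta),\qquad\ell U(\vartheta)=\theta_{j-M}.
\]
The first equation of \eqref{bvp} expresses all the $\theta_i$ in terms of $\phi$ and the $\tilde W_i$. The remaining equations then form a fixed point problem for $(\tilde W_i)$, with Lipschitz constant $\preceq K^{-1/3}$. It has a holomorphic solution with $|\vartheta|+\max_i\|\tilde W_i\|\preceq|\phi|$.

Let $f(\phi)$ be the difference between the two sides of one of the equations \eqref{flow}, evaluated on $\tilde W_j$ and $\tilde W_{j+1}$. It is holomorphic and bounded by $1$. We claim that its Taylor coefficients of degree at most three are $O(K^{C-cM})$.

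By Cauchy's estimates, the coefficients of $h(\phi)$ and $m(\tilde W_{j+M})$ of these degrees are at most $K^C$. By the first formula of Lemma \ref{lem:graphs}, the same holds up to degree two for $\bar v$ at level $j+M$. At levels $j$ and $j+1$, therefore, the coefficients of $\bar v$ up to degree two are at most $K^{C-M/2}$. Its cubic coefficients play no role, since $\bar v$ enters $a$ and $\Gamma$ only in products. So at these two levels, to third order and with coefficient errors $O(K^{C-cM})$,
\[
\frac{\epsilon a}{1+\alpha}=1+(\tfrac13I+c_1)h^2,\qquad\frac{\epsilon b}{1+\alpha'}=1,\qquad g=h+(-\tfrac53I+c_2-c_1)h^3 .
\]
Since $I$ increases by $\iota$ between the two levels, the claim follows. Cauchy's estimate for the remainder now gives $|f(\phi)|\le K^{C-cM}+K^C|\phi|^4$.

Take $\phi=\ell W_{j+M}$, which is $\preceq K^{-B}$ by Corollary \ref{cor:crude}. By Lemma \ref{lem:shadow}, the true and reference kernels at levels $j$ and $j+1$ differ by $\preceq K^{-9B}$. This proves \eqref{flow}.
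\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\paragraph{The first levels.} Let $j\le100$, so that $\mu\sim K^{-B}$ and $n_j\le K^{120}$. The second coordinate is a lazy simple random walk, whatever the marks. Hence the duration of a block has an exponential tail on the scale $\Lambda^2n_j$.

Compare the two versions of a legal game in (a). Their transition rules differ only during the blocks starting in $Q$, and on at most one later step for each mark left by those blocks. At each such step the rules differ by $O(\mu)$. So the laws differ by $\preceq\mu n_j$, which proves (a).

When both drifts are zero, w.o.p.\ the stopping rules reduce to the coin rule, under which a block has law $\gamma_{n_j/6,n_j/6}$. In general, the likelihood ratio of a bounded number of blocks with respect to this case is w.o.p.\ $1+O(N\mu n_j)$. Its linear term is odd under reflection of the first coordinate, and the remainder is $\preceq\mu^2n_j^2$. It follows that
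\[
6a_j/n_j=1+O(K^{C-2B}),\qquad6b_j/n_j=1+O(K^{C-2B}),\qquad\|W_j\|\preceq\mu n_j .
\]
This proves (b), the first two conditions in (c), and the bound on $W_2$ used in Corollary \ref{cor:crude}.

The mean horizontal displacement of a block is $\frac13\E[(\beta+\mu)|\mc R|-\mu T]$, where $T$ is its duration and $\mc R$ is the set of sites that it marks for the first time. For an isolated block $\E|\mc R|\sim rn_j$. An earlier block removes its own range from $\mc R$, and $\sum_x|\mc R_1\cap(\mc R_2+x)|=|\mc R_1||\mc R_2|$. By the likelihood ratio estimate, as $\mu\downarrow0$,
\begin{equation}\label{initial}
m_j\sqrt{a_j}=\frac{n_j}3\big((\beta+\mu)r-\mu+o(\mu)\big),\qquad\Gamma_j=-\frac{n_j^2}3\big((\beta+\mu)r^2+o(\mu)\big).
\end{equation}

For $J\ge100$, call $\beta$ \emph{$J$-balanced} if $|m_j|\le\Lambda_jK_j^{-B}$ for $100\le j\le J$. For such $\beta$, \eqref{initial} gives $(\beta+\mu)r\sim\mu$ and $g_j\sim-12r\mu$ for $j\le100$. Thus $(\mathrm H_j)$ holds for $j\le100$.

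\paragraph{The induction.} We claim that if $\beta$ is $J$-balanced, then $(\mathrm H_j)$ holds for $j\le J+1$. Assume that it holds for $j\le J$. Parts (a) and (b) at level $J+1$ are given by Proposition \ref{prp:a} and Corollary \ref{cor:crude}. For $B^3\le j\le J-B^2$, Proposition \ref{prp:flow} gives
\begin{equation}\label{summed}
g_{j+1}^{-2}-g_j^{-2}=\frac{5\log K_j}{48\pi^2}+O(K_j^{C-B}),\qquad
\frac{a_{j+1}}{b_{j+1}}|g_{j+1}|^{1/5}=\frac{a_j}{b_j}|g_j|^{1/5}\big(1+O(K_j^{C-3B})\big),
\end{equation}
and $b_{j+1}/n_{j+1}=(b_j/n_j)(1+O(K_j^{C-4B}))$. Since $K_j^{2B}=\mu^{-2}+j$, the sum $\sum_jK_j^{C-3B}$ tends to zero with $\mu$. At each of the boundedly many other levels, $g_j$, $a_j/n_j$ and $b_j/n_j$ change by a factor $1+o(1)$, by Corollary \ref{cor:crude}. Hence, as $\mu\downarrow0$ and uniformly in $J$,
\[
g_{J+1}^{-2}\sim\frac1{(12r\mu)^2}+\frac{5\log n_{J+1}}{48\pi^2}=\frac{D_{J+1}^{10}}{(12r\mu)^2},\qquad\frac{a_{J+1}}{b_{J+1}}\sim D_{J+1},\qquad b_{J+1}\sim\frac{n_{J+1}}6 .
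\]
The sign of $g_j$ does not change, so (c) holds and the claim follows.

\paragraph{The choice of $\beta_0$.} The stopping rules do not depend on $\beta$, so each $m_j$ is continuous in $\beta$. By \eqref{initial} and $1/2<r<1$, there is a closed interval of $100$-balanced values in $(0,\mu)$ on which $m_{100}$ takes both values $\pm\Lambda K^{-B}$.

Suppose that we have such an interval at level $J$. At a point where $m_J=\pm\Lambda_JK_J^{-B}$, the bound $|g_J|\le CK^{-B}$ and \eqref{crude} give $\pm m_{J+1}>\Lambda_{J+1}K_{J+1}^{-B}$. So the interval contains one of the same kind at level $J+1$. Let $\beta_0$ be a point of all these intervals.

For $\beta=\beta_0$, \eqref{summed} holds for every $j\ge B^3$. Now fix $\mu$ and let $j\to\infty$. Then $g_j^{-2}\sim5\log n_j/(48\pi^2)$, and $(a_j/b_j)|g_j|^{1/5}$ has a positive limit. This limit is asymptotic to $(12r\mu)^{1/5}$ as $\mu\downarrow0$. Therefore
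\begin{equation}\label{ratio}
a_j/b_j\sim\sigma^2(\log n_j)^{1/10},
\end{equation}
with $\sigma$ as in the theorem.

\paragraph{The invariance principle.} Given $n$, choose $j$ with $\sqrt{K_j}\,n_j\le n<\sqrt{K_{j+1}}\,n_{j+1}$, and divide ERWD into level-$j$ blocks. W.o.p.\ the free walk has fewer than $N$ starts in each cell during its first $K^2$ steps. By Proposition \ref{prp:trunc}, the first $K^2$ block displacements can therefore be coupled with independent steps of law $\gamma_{a_j,b_j}$, with failure probability tending to zero.

Let $\tau_t$ be the time at which block number $\lfloor nt/(6b_j)\rfloor$ ends. By Donsker's theorem for triangular arrays,
\[
\sqrt{3/n}\,\Big(\sqrt{b_j/a_j}\;\omega^{[1]}_{\tau_t},\ \omega^{[2]}_{\tau_t},\ \omega^{[3]}_{\tau_t}\Big)
\]
converges to standard Brownian motion. On this scale each block has diameter $O(\Lambda K^{-1/4})$, which tends to zero.

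To identify the clock, count the successive displacements of $\omega^{[2]}$ of size $\eta\sqrt n$. Let $n\to\infty$ and then $\eta\downarrow0$. By the convergence just proved, their number up to time $\tau_t$ is asymptotic in probability to $t/(3\eta^2)$. Since $\omega^{[2]}$ is a lazy simple random walk, their number up to time $sn$ is asymptotic to $s/(3\eta^2)$. Hence $\tau_t/n\to t$ in probability, and by monotonicity the convergence is locally uniform. Together with \eqref{ratio} and $\log n_j\sim\log n$, this proves the theorem. \qed

\medskip\noindent\emph{Proof of Corollary \ref{cor:main}.}
By the theorem, the probability that $\omega^{[1]}$ has visited a given integer by time $n$ tends to $1$. So $\omega^{[1]}$ is almost surely unbounded above and below. Its steps have size at most $1$, so it is recurrent.

By Proposition \ref{prp:crowd}(i), w.o.p.\ one of the first $N_j$ level-$j$ blocks moves the second coordinate by at least $\sqrt{n_j}$. W.o.p.\ this takes more than $n_j^{9/10}$ steps. Negligible probabilities are summable in $j$. So almost surely, for all large $j$,
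\[
\max_{k\le n_j^{9/10}}|\omega_k|\le CN_j\Lambda_j\sqrt{n_jD_j}=n_j^{1/2+o(1)}.
\]
Since $n_{j+1}=n_j^{1+o(1)}$, it follows that $\omega_n/n\to0$. \qed

\end{document}
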